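# Orientable prime components of real uniruled threefolds are Seifert fibred

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let M be a closed 3-manifold that is either orientable and prime, or geometric. We prove that M is a component of the real locus of a smooth projective uniruled threefold if and only if M is Seifert fibred. This proves a conjecture of Kollár for all torus bundles and all orientable prime manifolds, and settles a conjecture of Mangolte. The obstruction holds for Lagrangian embeddings, and answers the question of Mangolte and Welschinger: uniruled six-manifolds contain no Sol Lagrangians.

## 1. Introduction

All 3-manifolds are closed and connected unless stated otherwise. "Seifert fibred" is meant in the sense of Scott [Sc], which includes non-orientable manifolds. A *real component* of a smooth projective real variety X is a connected component of X(ℝ).

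### Previous results

Kollár [K2, Theorem 6.6] proved the following. Let X be a uniruled real threefold with X(ℝ) orientable. Up to connected sums with copies of ℝP³ and S¹×S², each real component is

1. Seifert fibred,
2. a connected sum of lens spaces,
3. a torus bundle over S¹, or doubly covered by one, or
4. one of finitely many possible exceptions.

The exceptions come from Fano threefolds with terminal singularities, and no explicit list is known. Kollár conjectured that the exceptions and the non-Seifert torus bundles never occur ([K2, Conjecture 6.7], as stated in [HM2]). The best results to date are these.

- Viterbo and Eliashberg excluded manifolds of negative curvature [EGH, Kh].
- Huisman and Mangolte realised all orientable Seifert manifolds and all connected sums of lens spaces [HM1, HM2].
- Mangolte and Welschinger [MW] showed that a Lagrangian Sol torus bundle in a uniruled six-manifold bounds a symplectic disc of Maslov index zero. This excludes such bundles from smooth real Fano threefolds, and Sol manifolds from orientable real del Pezzo fibrations. It absorbs the non-Seifert part of item 3 into item 4. They asked whether Sol Lagrangians exist at all.
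- Mangolte conjectured in 2004 that the orientable geometric components are exactly the orientable Seifert manifolds [Ma, Conjecture 6.1]. The open case was that of Sol components coming from singular Fano threefolds. He also asked for uniruled models of non-orientable Seifert manifolds [Ma, §6].
- For special ambient spaces, such as ℂⁿ and ℂPⁿ, aspherical Lagrangians are constrained by work of Fukaya, Irie and Li [Fu, Ir, Li]. Fukaya suggested that his method might extend to uniruled manifolds.

See [Ki] for a recent account of the Fano case.

### New results

Call a closed symplectic six-manifold (X,ω) *uniruled* if some genus zero Gromov–Witten invariant

⟨pt, a₁, …, a_k⟩_A, with A ≠ 0 and all a_i of even degree,

is nonzero. Smooth projective uniruled threefolds have this property, by Kollár [K3, Theorem 4.2.10] and Ruan [Ru]. So do the manifolds that are uniruled in the sense of [MW], since their condition implies that the quantum product pt ⋆ [ω] is nonzero.

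**Theorem A.** *Let L be a Lagrangian submanifold of a uniruled symplectic six-manifold.*

*(a) If L is orientable and prime, then L is Seifert fibred.*

*(b) Whether orientable or not, L is not a Sol manifold.*

**Theorem B.** *Let M be a 3-manifold that is either orientable and prime, or geometric. Then M is diffeomorphic to a real component of a smooth projective uniruled threefold if and only if M is Seifert fibred.*

Thus non-Seifert torus bundles never occur, and Kollár's theorem has no prime exceptions. No condition is imposed on the other components of X(ℝ). In the "if" direction of Theorem B, the non-orientable case is new. We do not decide whether Kollár's theorem has exceptions that are nontrivial connected sums.

### Method

A related mechanism appears in Kollár's paper on conic bundles [K1]. There the real fibres are conics that sweep out the real locus by circles. Orientability forces the anticanonical degree of a real rational curve to be even [K1, §2 and Lemma 7.3]. So a conic cannot split into two real lines, and this leads to the Seifert structure.

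We use a similar parity principle without a fibration. Following Eliashberg, we degenerate a rational curve by stretching the neck around L, and the Maslov number takes the place of the anticanonical degree. A suitable neck forces the curve to split off four discs, whose Maslov numbers, corrected for incidence conditions, are positive with sum at most 4. Parity makes each at least 2, which is impossible. Parity is used similarly for Lagrangian surfaces in [We, CM].

The main work is to construct such necks. For Sol we use non-convex domains in T\*L (§4). For graph manifolds, which need not carry metrics of nonpositive curvature, we use collapsing metrics (§§5–6). The realisation in §7 develops the approximation and quotient constructions of [K1, §10]. No virtual techniques are used.

## 2. The parity obstruction

Let L be a 3-manifold and λ = p dq the Liouville form on T\*L. A *domain* is a set W = {H ≤ 1}, where H is fibrewise homogeneous of degree one, and smooth and positive off the zero section. Its boundary Y has contact form α = λ|_Y, whose Reeb flow is the Hamiltonian flow of H.

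The cotangent fibres define a Lagrangian subbundle 𝒱 of ξ = ker α. The *index* μ(γ) of a nondegenerate closed Reeb orbit is its Conley–Zehnder index relative to 𝒱: compute it in any trivialisation of ξ, and correct by the Maslov index of 𝒱 in that trivialisation. For a geodesic flow, μ is the Morse index of the closed geodesic (Viterbo; see [CM, Lemma 2.1]).

We call γ orientation-preserving or reversing according to its projection to L. In the first case, μ is the Conley–Zehnder index in a trivialisation coming from one of 𝒱.

**Definition.** A domain is *T-fair* if every closed orbit of period ≤ T is nondegenerate and has index 0 or 1, and has index 0 if it is an iterate γʲ, j ≥ 1, of an orientation-reversing orbit. It is *T-good* if, in addition, μ(γʲ) = μ(γ) whenever γʲ has period ≤ T.

**Lemma 2.1.** *There is a universal constant N such that, if W is NT-fair, then 2W contains a T-good domain.*

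We prove this in §3. Consider the following condition on L.

> (∗) Some compact subset of T\*L contains a T-fair domain for every T.

**Theorem 2.2.** *If L satisfies (∗), it has no Lagrangian embedding in a uniruled symplectic six-manifold.*

*Proof.* Suppose that L ⊂ X is Lagrangian and ⟨pt, a₁, …, a_k⟩_A ≠ 0.

**Step 1: constraints.** By the fundamental class and divisor axioms, we may assume that each a_i has degree 4 or 6. After multiplication by integers, the a_i are dual to disjoint closed oriented submanifolds Z_i of dimension 2 or 0. By general position, these miss a closed Weinstein neighbourhood U of L. Put d_i = 4 − dim Z_i, an even number. The dimension formula gives

2c₁(A) = 4 + Σ d_i.  (1)

For every compatible almost complex structure and every point of X, there is a stable genus zero map in class A passing through that point and meeting all Z_i. Otherwise the invariant would vanish, by Gromov compactness [MS].

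Fix T > ω(A). Scaling a domain scales all periods by the same factor. So (∗) and Lemma 2.1 give a T-good domain W in the interior of U. Being T-good is an open condition, so we may assume that all closed orbits on Y = ∂W are nondegenerate.

**Step 2: index inequalities.** Identify T\*L∖L with ℝ×Y by (s,y) ↦ eˢy. Choose compatible almost complex structures as follows:

- J_Y on ℝ×Y, cylindrical;
- J₊ on X∖L, equal to J_Y on W∖L;
- J₋ on T\*L, equal to J_Y outside W.

We call finite energy punctured spheres in these spaces *middle*, *top* and *bottom* curves, respectively.

A top curve u extends continuously to a compact surface with boundary on L. Let m(u) be its Maslov number. The parity principle reads

m(u) ≡ ⟨w₁(L), ∂u⟩ mod 2.  (2)

In dimension six, the Euler characteristic term of the Fredholm index vanishes. Writing Σ₊ and Σ₋ for sums over positive and negative punctures, we have

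ind u = m(u) − Σ₋ μ for top curves,

ind u = Σ₊ μ − Σ₋ μ for middle and bottom curves.

We use two standard facts ([Dr], [Wl, Chapters 6–8]). Every nonconstant curve is a branched cover of a somewhere injective, or *simple*, curve. For generic almost complex structures, simple curves meeting the region where the structure may vary form manifolds of dimension ind; the same holds in the symplectisation for generic J_Y.

Every nonconstant top curve meets X∖W, by the maximum principle. Choose J_Y, J₊ and J₋ generically. Then choose x ∈ int W and the Z_i in general position with respect to all evaluation maps. Each marked point adds 2 to the dimension, so simple curves v satisfy:

- **(T)** if v is a top curve, then ind v ≥ Σ d_i, summed over the Z_i that v meets;
- **(M)** if v is a middle curve, then ind v ≥ 0;
- **(B)** if v is a bottom curve through x, then ind v ≥ 4.

**Step 3: stretching.** Let J_n equal J₊ outside e⁻ⁿW, and the rescaled J₋ on e⁻ⁿW. It is ω-compatible. Take stable J_n-holomorphic maps in class A through e⁻ⁿx and the Z_i.

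Pass to a subsequence of fixed combinatorial type and apply the compactness theorem [BEHWZ] to the components. The limit is a building with a top level, possibly some middle levels, and a bottom level passing through x. Its components, joined along nodes and matching punctures, form a tree. The top level meets every Z_i and represents the image of A in H₂(X,L). Hence

Σ_{u top} m(u) = 2c₁(A).  (3)

By Stokes' theorem, the total period of the ends of the top level is at most its area inside W. This is at most ω(A). The total period does not increase on passing to lower levels. So every asymptotic orbit has period less than T.

Call a puncture *odd* if its orbit has index 1. Since W is T-good, a puncture of a multiple cover is odd exactly when its image on the underlying simple curve is odd.

**Step 4: counting.** Assign each Z_i to one nonconstant top component that meets it. For a top component u, define

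e(u) = m(u) − Σ d_i, summed over the Z_i assigned to u.

By (1) and (3),

Σ_{u top} e(u) = 4.  (4)

Suppose that u covers the simple curve v, and that v has o(v) odd punctures. By (T), m(v) ≥ o(v) + Σ d_i ≥ 0, where the sum is over the Z_i that v meets. Since m(u) is a positive integer multiple of m(v), we get e(u) ≥ o(v). Constant components have e = 0. Thus e(u) ≥ 0 always, and e(u) ≥ 1 if u has an odd puncture.

Let u₀ be a nonconstant bottom component through x. By (B), it has at least four odd punctures. Cutting the tree at these punctures gives four disjoint subtrees B₁, …, B₄ not containing u₀. Let e(B_j) be the sum of e over the top components of B_j.

By (M), a middle component with an odd negative puncture has an odd positive puncture. Following odd punctures upwards, we reach a top component of B_j with an odd puncture. So e(B_j) ≥ 1.

The orbit joining B_j to u₀ has index 1, so it is orientation-preserving. Project the middle and bottom components of B_j to L. This shows that the total boundary of its top components is homologous, up to sign, to the projection of that orbit. By (2), and because the d_i are even, e(B_j) is even.

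Hence e(B_j) ≥ 2 for each j, and Σ e(u) ≥ 8. This contradicts (4). ∎

## 3. Proof of Lemma 2.1

We remove orbits whose index alternates by a period-doubling modification. The idea is modelled on Bao and Honda's elimination of elliptic orbits in dimension three [BH].

We use Yorke's inequality [Yo]: a nonconstant periodic solution of an autonomous Λ-Lipschitz differential equation in Euclidean space has period at least 2π/Λ.

Fix an even function g₀ on ℝ² that equals |v|² outside a compact set and has exactly three critical points, all nondegenerate: a saddle at 0 and minima at ±v₀. For example, add to |v|² a suitable bump in v₁, cut off slowly in v₂. Put N₀ = sup‖Hess g₀‖ and N = 2N₀.

Let W be NT-fair. There are finitely many simple orbits γ for which μ(γʲ) is not constant among the iterates of period ≤ T. We treat each in its own small tube. Such a γ is orientation-preserving, and its period ℓ satisfies 2ℓ ≤ T.

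**The linearised return map P.** The parity of μ(γʲ) is determined by the sign of det(I − Pʲ). This sign depends on j only if P has an odd number of eigenvalues in (−1,0). So P = P₁ ⊕ P₂, where P₁ is negative hyperbolic and P₂ is positive hyperbolic or elliptic.

If P₂ were hyperbolic, then μ(γʲ) = jk with k odd, which is impossible for j = 2. So P₂ is conjugate to a rotation by 2πθ, and

μ(γʲ) = jk + 2⌊jθ⌋ + 1, with k odd.

Put σ = θ + k/2. Then μ(γ²ʲ) = 2⌊2jσ⌋ + 1, and this must equal 1 whenever 2jℓ ≤ NT. Hence 0 < σ < 2ℓ/(NT).

Now −P₂ is conjugate to the rotation by 2πσ. So, in suitable symplectic coordinates w = (u,v) ∈ ℝ²×ℝ², the map −P is the time-ℓ map of the Hamiltonian vector field X_Q of

Q = ρu₁u₂ + ν|v|², where ρ ≠ 0 and 0 < ν = πσ/ℓ < π/(N₀T).  (5)

**A normal form.** Let Φ(t) be the linearised flow on ξ. The frame Φ(t)exp(−tX_Q) changes sign after time ℓ. Moser's argument gives coordinates on a tube around γ,

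(ℝ×B⁴)/((t,w) ∼ (t+ℓ,−w)),

which induce this frame and in which α = (dt + λ₀)/(1 + G). Here λ₀ is the radial primitive of the symplectic form on ℝ⁴, and G = Q + O(|w|³).

The orbit γ² has Conley–Zehnder index 1 in this frame, and μ(γ²) = 1. So the frame computes μ for orbits going an even number of times around the tube.

Cutting off the cubic remainder near γ is a C²-small change of α. By nondegeneracy, it creates no orbit of period ≤ T. We may therefore assume G = Q on a smaller tube, which meets no other orbit of period ≤ T.

For any even function G(w), the Reeb equations are

ẇ = X_G(w),  ṫ = 1 + G − ½ w·∇G.

**The modification.** Let χ(u) be an even cutoff function, equal to 1 near 0 and with small support. For small r > 0, replace Q by

G_r = Q + ν χ(u) (r²g₀(v/r) − |v|²).

As r → 0, the contact forms and their Reeb fields converge uniformly to the old ones. In particular, the new form is that of a domain in 2W. Also, closed orbits of period ≤ T that meet the modified region converge to iterates of γ. For small r they therefore lie in the part of the tube where χ = 1.

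There the equations for u and v decouple, and periodicity forces u = 0. The function v is periodic with period at most 2T, and solves a νN₀-Lipschitz equation. By (5) and Yorke's inequality, it is constant.

So these orbits are the iterates of the core γ and of one new orbit γ′, given by v = ±rv₀. The orbit γ′ goes twice around the tube.

The core is now hyperbolic, and γ² has index 0. Hence all its iterates have index 0. Along an iterate of γ′ of period ≤ T, the u-block is hyperbolic and contributes 0. The v-block is a positive rotation through an angle less than π, and contributes 1. So all these iterates have index 1, and γ′ is orientation-preserving. The resulting domain is T-good. ∎

## 4. Sol manifolds

**Proposition 4.1.** *Every Sol manifold L satisfies (∗).*

*Proof.* Write the Sol metric as e⁻²ᶻdx² + e²ᶻdy² + dz². Its isometry group is generated by left translations and the eight maps (±x, ±y, z), (±y, ±x, −z) [Sc]. Put

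a = eᶻp_x, b = e⁻ᶻp_y, c = p_z,

E = a² + b² + c², C = ab = p_x p_y.

The functions a, b, c are left-invariant, and E and C² are invariant under all isometries. So for K > 0,

H = (E² + KC²)^{1/4}

defines a domain W_K inside the unit codisc bundle of L. We show that, given T, every sufficiently small nondegenerate perturbation of W_K is T-fair when K is large.

**The closed orbits.** On H = 1 we have X_H = ½E X_E + ½KC X_C. The flow of C fixes a, b and c. Consequently E and C are conserved, and the unit vector w = (a,b,c)/√E satisfies

ẇ = E^{3/2} V(w), where V(w) = (w₁w₃, −w₂w₃, w₂² − w₁²).

We claim that, for large K, w is constant along the lift of every closed orbit of period ≤ T.

Suppose not, along a sequence K → ∞. Isometries act on w through elements of order at most 4. So we obtain nonconstant periodic orbits of V with period at most 4TE^{3/2} ≤ 4T. By Yorke's inequality, E is bounded below. Since |C| ≤ K^{−1/2}, it follows that w₁w₂ = C/E → 0.

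A subsequence therefore converges to a periodic, possibly constant, solution on one of the invariant circles w₁ = 0 or w₂ = 0. On each of these w₃ is monotone, so the limit is a pole (0,0,±1). But the poles are hyperbolic equilibria of V on the sphere, and no other complete orbit stays close to them. This proves the claim.

The zeros of V give two kinds of orbits: *vertical* ones, with a = b = 0, and *horizontal* ones, with c = 0 and |a| = |b|.

**Vertical orbits.** Along these, H − √E vanishes to fourth order. So the linearised flow is that of the geodesic flow. Every plane containing ∂_z has curvature −1. Hence all closed vertical orbits, including iterates, are nondegenerate of index 0.

**Horizontal orbits.** By symmetry, assume p_x, p_y > 0. Put z₀(p) = ½ log(p_y/p_x), and

ζ = z − z₀(p), x̃ = x − p_z ∂z₀/∂p_x, ỹ = y − p_z ∂z₀/∂p_y.

This change of position coordinates preserves λ, and E = 2C cosh 2ζ + p_z². Therefore

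H = h + h⁻³(4C²ζ² + Cp_z²) + O(|(ζ,p_z)|⁴), where h = (4+K)^{1/4} √(p_x p_y).

On a horizontal orbit, ζ = p_z = 0, h = 1 and C = (4+K)^{−1/2}. In these coordinates 𝒱 is constant along the orbit, and the linearised flow Φ(t) on ξ is the direct sum of two blocks:

- a shear, generated by a negative semidefinite quadratic form of rank one, because h is concave;
- a positive rotation with angular velocity 4C^{3/2}.

Take K so large that 4C^{3/2}T < π.

After an isometry, the lifted orbit projects to the line x = y, z = 0. The deck transformation that closes it is either a translation along this line, or such a translation composed with (x,y,z) ↦ (y,x,−z). Both preserve orientation.

In the first case, the rotation block contributes 1 to the index. The shear has nullity one, and contributes −1 or 0 after a small nondegenerate perturbation of the path. So every nearby nondegenerate path has index 0 or 1.

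In the second case, the deck transformation acts on ξ by −I, and the return map is −Φ(ℓ), where ℓ is the period. No Φ(t) with t ≤ T has eigenvalue −1. So the orbit is nondegenerate, and its index is unchanged if Φ is replaced by the identity. What remains is the path of rotations through angles from 0 to π in SO(2) ⊂ U(2), which trivialises 𝒱. Its index is 1 − 1 = 0.

**Perturbation.** Under a C^∞-small nondegenerate perturbation of W_K, every closed orbit of period ≤ T is close to one of the orbits above, together with its linearised flow. So it has index 0 or 1. If it is orientation-reversing, it is close to a vertical orbit, and its iterates of period ≤ T have index 0. ∎

## 5. A curvature criterion

For a Riemannian 3-manifold, let κ₁ ≤ κ₂ ≤ κ₃ be the eigenvalues of the curvature operator R. Thus κ₃ is the largest sectional curvature at the point. Put

F(R) = 3κ₂ + 4κ₃ = 3(κ₂ + κ₃) + κ₃.

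This function is convex and positively homogeneous in R, hence subadditive.

**Proposition 5.1.** *Let L be orientable and let g\* be a metric on L. Suppose that for every δ > 0 there is a metric g ≤ g\* with κ₃ < δ and F ≤ 0 everywhere, and F < 0 at some point. Then L satisfies (∗).*

*Proof.* Given T, take such a metric g with δ = 1/(400T²).

**Making F negative.** We use a conformal change in the spirit of Ehrlich [Eh]. Choose a closed ball on which F < 0, and a Morse function ψ whose critical points all lie in its interior. Put φ = e^{Λψ}.

Up to a positive factor, the curvature operator of e^{2ηφ}g is R − ηS + O(η²). Here, for orthonormal e and e′,

⟨S(e∧e′), e∧e′⟩ = Hess φ(e,e) + Hess φ(e′,e′).

The eigenvalues of −S/(Λ²φ) are −|dψ|², −|dψ|² and 0, up to O(1/Λ). So for large Λ, F(−S) is negative and bounded away from zero outside the ball. By subadditivity, e^{2ηφ}g has F < 0 everywhere for small η > 0.

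The conditions F < 0 and κ₃ < δ are open. By the bumpy metric theorem [An], a further small perturbation makes all closed geodesics nondegenerate. The unit codisc bundle of the resulting metric lies in the radius two codisc bundle of g\*. It remains to show that a closed geodesic γ of length ℓ ≤ T has Morse index at most 1.

**The index bound.** Suppose that the index form

I(V) = ∫ (|V′|² − ⟨R_γV, V⟩)

is negative definite on a two-dimensional space 𝒫 of periodic normal fields. Here R_γ is the Jacobi operator. Give 𝒫 the norm ‖V‖² = ℓ⁻¹∫|V|².

If V ∈ 𝒫 and ‖V‖ = 1, then ∫|V′|² ≤ δℓ, and so ∫|V′| ≤ ℓ√δ ≤ 1/20. Since |V| = 1 somewhere, 19/20 ≤ |V| ≤ 21/20 everywhere. Thus, at each point, the evaluation map from 𝒫 to the normal plane has singular values in [19/20, 21/20].

Let V₁, V₂ be an orthonormal basis of 𝒫, and let ρ₁ ≤ ρ₂ be the eigenvalues of R_γ. By interlacing, ρ₁ ≤ κ₂ and ρ₂ ≤ κ₃. At each point there are t₁, t₂ ∈ [(19/20)², (21/20)²] with

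Σ_i ⟨R_γV_i, V_i⟩ = t₁ρ₁ + t₂ρ₂ ≤ t₁κ₂ + t₂κ₃.

The right side is negative. Indeed, F < 0 gives κ₂ < 0, which suffices if κ₃ ≤ 0. If κ₃ > 0, use t₂ < 4t₁/3 and F < 0.

Hence I(V₁) + I(V₂) > 0, a contradiction. ∎

## 6. Proof of Theorem A

Part (b) follows from Theorem 2.2 and Proposition 4.1.

For (a), let L be orientable, prime and not Seifert fibred. By Perelman's geometrisation theorem and the geometric decomposition [AFW, Chapter 1], one of the following holds.

1. L is a Sol manifold.
2. L is hyperbolic, or its torus decomposition has a hyperbolic piece.
3. A nonempty family of disjoint tori and one-sided Klein bottles cuts L into Seifert pieces with hyperbolic base orbifolds. At each torus, the two adjacent fibre classes are linearly independent. At each Klein bottle, the adjacent boundary torus has a deck involution ι, and its fibre class φ is linearly independent of ι_*φ.

The independence in case 3 expresses minimality of the decomposition.

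By Theorem 2.2, it suffices to verify (∗). Case 1 is done.

In case 2, L has a metric of nonpositive curvature that is negatively curved on an open set. This is clear if L is hyperbolic. Otherwise it is Leeb's metric [Le, Theorem 3.3], which is obtained on each hyperbolic piece by modifying the cusps and rescaling [Le, Proposition 2.3]. Proposition 5.1 applies to this single metric.

Case 3 is covered by the next proposition.

**Proposition 6.1.** *In case 3, L satisfies the hypothesis of Proposition 5.1.*

*Proof.* The interior of each piece has a complete finite volume ℍ²×ℝ metric. Write it as g_base + θ², where the vertical form θ is defined up to sign, and rescale the vertical direction so that regular fibres have length 1. We may take all gluing maps, and the involutions ι, to be affine.

At a splitting torus Σ, choose linear coordinates (x₁,x₂) in which the two fibre classes are the standard basis vectors. In the cusp on the first side, the metric is

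dz² + c²e⁻²ᶻdx₂² + (dx₁ + b₁dx₂)²,

for constants c > 0 and b₁. The second side is similar, with the indices exchanged.

Truncate the cusps and join them by a neck Σ×[−13,13], attached to the first side at z = −13. At a Klein bottle, use the fibre classes φ and ι_*φ, and divide the neck by (ι, z ↦ −z). In that case b₁ = b₂, and the linear part of ι exchanges x₁ and x₂. The metric below is invariant under this involution.

On the truncated pieces we use g_base + ε²θ². The metric on the necks depends on ε and on a large parameter n.

**The profile.** Let s(t) = eᵗ/(1+eᵗ). Fix a smooth nondecreasing function χ, equal to 0 for z ≤ −10 and to 1 for z ≥ −9. Put

a(z) = 2n χ(z) s(3n(z−1)),  f(z) = exp ∫_{−∞}^z a,

D(z) = f″(z)/f(z) = a′(z) + a(z)²,  P(z) = a(z)a(−z).

Since s(t) ≤ eᵗ,

0 ≤ P ≤ 4n²e⁻⁶ⁿ.  (6)

We also have, for all z,

D(z) ≥ (3/2)(1 − e⁻³ⁿ) P(z).  (7)

To see this, abbreviate s = s(3n(z−1)), so that a′ ≥ 3n(1−s)a. For z ≤ 0, use s ≤ e⁻³ⁿ and a(−z) ≤ 2n. For z ≥ 0, use D = a(3n(1−s) + 2ns) ≥ 2na and a(−z) ≤ 2ne⁻³ⁿ.

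**The metric.** Fix a smooth function ψ, equal to 1 for z ≤ −9 and to 0 for z ≥ −8. For −11 ≤ z ≤ 0, set

g = dz² + ε²f(z)²(dx₁ + b₁ψ(z)dx₂)² + ε²f(−z)²dx₂².

For 0 ≤ z ≤ 11, exchange the indices 1 and 2 and replace z by −z. The two formulas agree on [−8,8].

For −13 ≤ z ≤ −11, set

g = dz² + ε²(dx₁ + b₁dx₂)² + r(z)²dx₂².

Here r is a positive decreasing convex function that joins ce⁻ᶻ smoothly to εf(−z). Such an r exists when ε is small in terms of n. Indeed, the required slope at the left end is −ce¹³. As ε → 0, the slope of the chord tends to −ce¹³/2, and the required slope at the right end tends to 0 from below. Treat [11,13] in the same way.

Choose ε also so that εf(11) ≤ 1. Then all these metrics are bounded above by one metric g\*, independent of n.

**The curvature.** Outside the regions |z| ≤ 11, the metric is locally the product of a line and a nonpositively curved surface. So κ₃ ≤ 0 and F ≤ 0 there.

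By symmetry, it remains to consider −11 ≤ z ≤ 0. Let e₀ = ∂_z, e₁, e₂ be the orthonormal frame corresponding to the three squares in g. Put

β = b₁ψ′(z) f(z)/f(−z),  q = ½β′ + aβ.

The level tori are flat. Their shape operator is parallel along them, with diagonal entries a(z), −a(−z) and off-diagonal entry β/2. The Gauss, Codazzi and Riccati equations give the curvature operator in the basis e₀∧e₁, e₀∧e₂, e₁∧e₂:

$$
\begin{pmatrix} -D(z)+\beta^2/4 & -q & 0\\ -q & -D(-z)-3\beta^2/4 & 0\\ 0&0& P+\beta^2/4\end{pmatrix}.
$$

Outside [−9,−8] we have β = q = 0. By (7), κ₃ = P and κ₂ ≤ −(3/2)(1 − e⁻³ⁿ)P. So F ≤ 0 for large n, with strict inequality at z = 0.

Now let z = −t with 8 ≤ t ≤ 9. From the definitions,

f(−t) ≤ 2,  f(t) ≥ ½e^{2n(t−1)},  P ≥ n²e^{−3n(t+1)},  D(t) ≥ 1.

Since 0 ≤ a ≤ 2n, it follows that

β² + q² = O(n²e^{−4n(t−1)}) = O(e⁻ⁿ)P.

We also have |2qξ₁ξ₂| ≤ 2q²ξ₁² + ½ξ₂². With (6) and (7), this shows that both eigenvalues of the upper 2×2 block are at most −(3/2 − o(1))P. The third eigenvalue is (1 + o(1))P. So F ≤ (−½ + o(1))P < 0.

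Finally, sup κ₃ → 0 as n → ∞, by (6). ∎

This completes the proof of Theorem A.

## 7. Proof of Theorem B

**Necessity.** A real component is Lagrangian for the Fubini–Study form of a real projective embedding. So Theorem A covers the orientable prime manifolds and the Sol manifolds.

Hyperbolic manifolds, orientable or not, are excluded by the theorem of Viterbo and Eliashberg. (They also satisfy (∗), since all their closed geodesics are nondegenerate of index 0.) Manifolds with one of the other six geometries are Seifert fibred [Sc, Theorem 5.3].

**Sufficiency.** Let M be Seifert fibred. Choose a metric in which all regular fibres have length 2π. This is possible by a conformal rescaling, because in the local models the length of the regular fibres extends to a smooth positive function on M.

Let P be the possibly disconnected double cover of M consisting of points together with an orientation of the fibre. The unit speed flow along the fibres is a circle action on P, and the deck involution τ reverses it. So O(2) acts on P, the reflection τ acts freely, and M = P/τ.

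We apply Nash's approximation argument equivariantly. By the Mostow–Palais theorem, P embeds equivariantly in an orthogonal representation V of O(2). Let π: Ω → P be the projection of a closed invariant tubular neighbourhood. Put f(v) = v − π(v), and let Q(v) be the orthogonal projection onto the normal space of P at π(v).

Approximate f and Q in the C¹ norm by polynomial maps f̃ and Q̃, with Q̃ symmetric. By averaging over O(2), make them equivariant. Let Π(v) be the spectral projection of Q̃(v) for the eigenvalues greater than ½. It is locally a Nash, that is, analytic and semialgebraic, function of v. Set

P′ = {v ∈ Ω : Π(v)f̃(v) = 0}.

The defining equation is equivalent to QΠf̃ = 0, and QΠf̃ is C¹-close to f. So it has exactly one solution on each normal disc, and this solution is transverse. Hence P′ is a compact invariant Nash submanifold of V, and π: P′ → P is an equivariant diffeomorphism.

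Let j: V → ℝᵐ be given by generators of the ring of τ-invariant polynomials. It separates τ-orbits, and is an immersion where τ acts freely. So M′ = j(P′) is a compact connected Nash submanifold diffeomorphic to M. Its Zariski closure Z is a geometrically irreducible threefold.

The Zariski closure of a component of P′ is a threefold with a nontrivial algebraic action of SO(2). It is uniruled, because the general orbit closures are rational curves. It dominates Z, so Z is uniruled.

We conclude with the argument of Artin and Mazur [BCR, §8.4]. At each point of M′, the complexified germ of M′ is a smooth analytic branch of Z. Normalisation separates branches. So M′ lifts to an open subset of the smooth real locus of the normalisation of Z.

Take a projective closure of this normalisation, and a resolution over ℝ that is an isomorphism over the smooth locus. The lift of M′ is open, compact and connected in the real locus of the resulting smooth projective uniruled threefold. It is therefore a real component diffeomorphic to M. ∎
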